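\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=2pt}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bphi}{\bar\phi}
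\newcommand{\hW}{\widehat{W}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Rigidity and arithmeticity for invariant random subsets]{Quasi-isometric rigidity and arithmeticity\\ for invariant random subsets in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an irreducible symmetric space of noncompact type and rank at least two, and let $D$ be any invariant random closed subset of $X$. We prove that almost surely every quasi-isometric embedding of $D$ into $X$ follows an isometry, with an error that depends only on $D$ seen from the point. We then determine when two independent samples of an ergodic law are quasi-isometric: this happens exactly when a sample has uniform self-quasi-isometries along an arithmetic approximate lattice. As a consequence, two independent invariant random subsets of $\SL_n(\Z)$, $n\ge3$, are quasi-isometric only if both are coarsely dense. This answers Ab\'ert's question on $\SL_3(\Z)$ for all invariant laws.
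\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quasi-isometries of invariant random sets}

By the theorems of Kleiner--Leeb \cite{KL}, Eskin--Farb \cite{EF} and Eskin \cite{Esk}, the quasi-isometries of a lattice in a simple Lie group of higher rank come from isometries of the symmetric space. A randomly translated lattice is an invariant random subset of the group, and all of its samples are isometric. For other invariant random subsets it is not clear whether two samples even have the same large-scale geometry.

Ab\'ert \cite{Abe} asked whether two independent random subsets of $\Z$, with the induced metric, are quasi-isometric. He asked the same for other Cayley graphs, and singled out $\SL_3(\Z)$. For Bernoulli subsets the answer is positive in $\Z$ and $\Z^n$, by Basu--Sly \cite{BS} and Basu--Sidoravicius--Sly \cite{BSS}. Li, Yu and Zheng \cite{LYZ} showed that it is negative in a product of two regular trees. They conjectured the same for higher-rank lattices and for Poisson processes in higher-rank symmetric spaces.

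In this article we treat simple Lie groups of higher rank and their lattices, and we answer the question for \emph{every} invariant law. The laws whose samples are quasi-isometric to each other turn out to be governed by arithmetic.

\subsection{Structure of quasi-isometric embeddings}

\begin{notation}
The following conventions hold throughout.
\begin{enumerate}
\item $X$ is an irreducible symmetric space of noncompact type and rank $r\ge2$, with base point $o$. The identity component of $\Isom(X)$ is denoted by $G$.
\item $\cS$ is the space of nonempty closed subsets of $X$, with the Chabauty topology. An \emph{invariant random subset} of $X$ is a random element of $\cS$ with $G$-invariant law.
\item Subsets carry the induced metric. A subset is a \emph{net} if it is $s$-dense for some $s<\infty$.
\item For an integer $\kappa\ge1$, a \emph{$\kappa$-embedding} is a map $\phi$ such that for all $x,y$,
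\begin{equation}\label{e:qi}
\kappa^{-1}(1+d(x,y))\le 1+d(\phi(x),\phi(y))\le\kappa(1+d(x,y)).
\end{equation}
It is a \emph{$\kappa$-quasi-isometry} if its image is also $\kappa$-dense. As $\kappa$ varies, these are the usual quasi-isometric embeddings and quasi-isometries.
\end{enumerate}
\end{notation}

Our first result needs no independence, ergodicity or moment assumption.

\begin{thmx}\label{tA}
Let $\mu$ be a $G$-invariant probability measure on $\cS$. There are a $G$-invariant conull Borel set $\Omega\subseteq\cS$ and Borel functions $\cR_\kappa\colon\Omega\times X\to[0,\infty)$, $\kappa\ge1$, with the following properties.
\begin{enumerate}
\item $\cR_\kappa(gD,gx)=\cR_\kappa(D,x)$ for $g\in G$, and $\cR_\kappa(D,\cdot)$ is $(2\kappa+1)$-Lipschitz.
\item For each $D\in\Omega$ and each $\kappa$-embedding $\phi\colon D\to X$, there is a unique $\gamma\in\Isom(X)$ such that
\begin{equation}\label{e:A}
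d(\phi(x),\gamma x)\le\cR_\kappa(D,x)\quad\text{for all }x\in D.
\end{equation}
\end{enumerate}
\end{thmx}

The isometry $\gamma$ does not depend on $\kappa$, and we call it the \emph{shadow} of $\phi$. The use of an equivariant error field follows \cite{LYZ}. If $D$ is a random translate of a lattice orbit, then $\cR_\kappa(D,\cdot)$ is constant on $D$ by (i). So Theorem~\ref{tA} contains the theorem that quasi-isometric embeddings of a lattice of $G$ into $X$ lie at bounded distance from isometries.

\subsection{Rigidity and arithmeticity for independent samples}

Let $H$ be a connected semisimple real Lie group with finite center, possibly trivial. Let $\Delta<G\times H$ be a lattice that meets $H$ trivially, and let $V$ be a compact neighborhood of the identity in $H$. The set
\[
M=\pr_G\bigl(\Delta\cap(G\times V)\bigr)
\]
is called a \emph{model set}. We call $\Lambda\subseteq G$ \emph{arithmetic} if $\Lambda\subseteq M\Phi$ and $M\subseteq\Lambda\Phi$ for some model set $M$ and some finite $\Phi\subseteq G$. The name is justified by Margulis' arithmeticity theorem. Lattices are model sets. So is the set of matrices in $\SL_3(\Z[\sqrt2])$ whose Galois conjugate lies in a given compact neighborhood of the identity.

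\begin{thmx}\label{tB}
Let $D$ and $D'$ be independent samples of an ergodic invariant random subset of $X$. The following are equivalent.
\begin{enumerate}
\item $D$ and $D'$ are quasi-isometric with positive probability.
\item $D$ and $D'$ are almost surely quasi-isometric.
\item Almost surely there are $\kappa$ and an arithmetic set $\Lambda\subseteq G$, each element of which is the shadow of a $\kappa$-quasi-isometry from $D$ to itself.
\end{enumerate}
If they hold, then almost surely a bounded neighborhood of $D$ contains $Mo$ for some model set $M$.
\end{thmx}

Model sets do give examples. Suppose that $\Delta$ projects densely to $H$, and let $(g,y)\Delta$ be a Haar random coset. Then $\pr_G((g,y)\Delta\cap(G\times V))\,o$ is an invariant random subset, and it lies at finite Hausdorff distance from $gMo$.

We now return to Cayley graphs. In the next two theorems, $\Gamma$ is a lattice in $G$ or in a connected finite cover of $G$, and it carries a word metric.

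\begin{thmx}\label{tC}
Suppose that $\Gamma$ is nonuniform, for example $\Gamma=\SL_n(\Z)$ with $n\ge3$. Let $S$ and $S'$ be independent random nonempty subsets of $\Gamma$, with arbitrary $\Gamma$-invariant laws. Then almost surely, $S$ and $S'$ are quasi-isometric if and only if both are nets in $\Gamma$.
\end{thmx}

Thus in $\SL_3(\Z)$, Ab\'ert's question has a positive answer only in the trivial case. Nonuniformity is needed: in a uniform lattice, the elements lying near a random translate of a nonuniform lattice form a counterexample. When the target has independent points, a short counting argument also excludes embeddings, for all lattices. This gives the conjecture of \cite{LYZ} on independent samples for simple groups.

\begin{thmx}\label{tD}
Let $D$ be an invariant random nonempty subset of $X$ or of $\Gamma$. Let $D'$ be independent of $D$, and either a Bernoulli subset of $\Gamma$ with parameter $p\in(0,1)$ or a Poisson process of constant intensity in $X$. Then almost surely there is no quasi-isometric embedding from $D$ to $D'$.
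\end{thmx}

We do not treat reducible symmetric spaces, nor the existence of embeddings between independent samples of two arbitrary laws.

\subsection{Background and earlier work}

Eskin \cite{Esk} studied a nonuniform lattice through the flats that spend little time in the cusps. Dru\c{t}u \cite{Dru} gave a proof with asymptotic cones, and Grayevsky \cite{Gra} extended her approach to maps with sublinear error. Fisher and Nguyen \cite{FN} simplified the study of a single flat, using the ergodic theorem and the work of Fisher and Whyte \cite{FW}. Section~\ref{s:flats} follows their method and checks that it uses nothing about the random set beyond invariance.

The hardest step in these works is the continuity of the boundary map. We replace it by a measurable form of Tits' theorem, Theorem~\ref{t:tits}, whose proof is a computation with root groups. For continuous maps of flag manifolds, related local results appear in \cite{KMX}.

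Approximate lattices in general groups were introduced by Bj\"orklund and Hartnick \cite{BH}. Their arithmeticity is due to Machado \cite{Mac} and Hrushovski \cite{Hru}, and we use Machado's theorem. The new point in Theorem~\ref{tB} is that quasi-isometries between independent samples produce an approximate lattice. Its discreteness comes from a drift argument of the kind familiar from the work of Margulis and Ratner. The proof of Theorem~\ref{tD} adapts the counting argument of \cite{LYZ}.

\subsection{Organization of the article}

Section~\ref{s:prelim} collects preliminaries. In Section~\ref{s:flats} we show that almost every flat is mapped near a flat. In Section~\ref{s:bdry} we identify the boundary map with an isometry, and in Section~\ref{s:error} we prove Theorem~\ref{tA}. Theorem~\ref{tB} is proved in Section~\ref{s:arith}, and Theorems~\ref{tC} and~\ref{tD} in Section~\ref{s:lattices}. Two elementary lemmas are left to the appendix.

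\section{Preliminaries}\label{s:prelim}

\subsection{Terminology from symmetric spaces}\label{ss:sym}

Let $\fg$ be the Lie algebra of $G$ and $K$ the stabilizer of $o$. Fix a Cartan subspace $\fa$ at $o$, with its Euclidean norm, and an open Weyl chamber $\fa^+$. Let $W$ be the Weyl group and $w_0$ its longest element. Let $\Sigma$ be the set of \emph{indivisible} restricted roots, and $\Sigma^+$ the set of positive ones. For $\beta\in\Sigma$ put $N_\beta=\exp(\fg_\beta\oplus\fg_{2\beta})$.

Let $Z$ be the centralizer of $\fa$, and let $P=NZ$ be the minimal parabolic subgroup, with unipotent radical $N$. The group $N$ is generated by the groups $N_\alpha$ with $\alpha$ simple. The space of chambers at infinity is $\cB=G/P$, with its Lebesgue measure class. The chambers $wP$ for which $\beta>0$ on $w\fa^+$ have common stabilizer $N_\beta Z$. The chambers opposite to $\xi=gP$ form the open conull set $O(\xi)=gNw_0P$, which $N$ parametrizes diffeomorphically.

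For $g\in G$ and $v\in\fa$ we write
\[
g[v]=g\exp(v)o,\qquad F_g=g[\fa],\qquad g[v]_\infty=\lim_{t\to+\infty}g[tv]\in\partial X\quad(v\ne0).
\]
The sets $F_g$ are the (maximal) \emph{flats}. A \emph{wall} of $\fa$ is a translate of some $\ker\beta$.

Let $\hW$ be the finite group of orthogonal maps of $\fa$ that permute the hyperplanes $\ker\beta$. An element $\sigma\in\hW$ preserving $\fa^+$ is called a \emph{symmetry}. Each element of $\hW$ is a product $w\sigma$ with $w\in W$ and $\sigma$ a symmetry. We put $w^\sigma=\sigma w\sigma^{-1}$, and let $\beta^\sigma\in\Sigma$ be the positive multiple of $\beta\circ\sigma^{-1}$ that lies in $\Sigma$. Fix a unit vector $v_0\in\fa^+$ fixed by all symmetries. The map $gP\mapsto g[v_0]_\infty$ identifies $\cB$ with an $\Isom(X)$-invariant subset of $\partial X$.

For each $\beta\in\Sigma$, the flat $F_e$ lies in a totally geodesic product $\ker\beta\times\mathbb H^2$. Fix $k_\beta\in K$ acting on this product as the rotation of $\mathbb H^2$ by $\pi/2$. Then $F_{k_\beta}$ meets $F_e$ exactly along $e[\ker\beta]$.

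\subsection{Asymptotic cones}

Fix a nonprincipal ultrafilter $\omega$. Given $t_n\to\infty$ and $y_n\in X$, let $X_\omega$ be the ultralimit of $(X,d/t_n,y_n)$. We use the following known results.

\begin{fact}\label{f:cone}
\leavevmode
\begin{enumerate}
\item $X_\omega$ is a Euclidean building modeled on $\fa$ with the walls above. If $d(y_n,g_no)=O(t_n)$, then $v\mapsto(g_n[t_nv])_n$ is a chart of an apartment. Every isometric copy of $\fa$ is an apartment \cite[Theorem~5.2.1 and \S4.6]{KL}.
\item The intersection of two apartments is, in each of them, a finite intersection of closed half-spaces bounded by walls \cite[\S4.4]{KL}.
\item A geodesic segment ending in an apartment $E$ can be prolonged geodesically by a ray in $E$. Indeed, spaces of directions are spherical buildings, in which each point has an antipode in every apartment \cite[\S\S3.6, 4.4]{KL}.
\item The image of a bi-Lipschitz embedding $f\colon\fa\to X_\omega$ lies in finitely many apartments \cite[\S7.2]{KL}.
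\item For such $f$, the points of $\fa$ having no neighborhood that is mapped into a single apartment form a set of Hausdorff dimension at most $r-2$ \cite[Lemma~1.9]{FW}.
\end{enumerate}
\end{fact}

\subsection{Stationary Lipschitz functions}

A \emph{gauge} is a continuous nondecreasing function $\theta\colon[0,\infty)\to[1,\infty)$ with $\theta(t)=o(t)$.

\begin{lemma}\label{l:sub}
Let $f\colon\fa\to[0,\infty)$ be a random $L$-Lipschitz function whose law is invariant under translations. There is a deterministic gauge $\theta$ such that almost surely $\sup_v(f(v)-\theta(|v|))<\infty$. Moreover, almost surely $\{f\le m\}$ has positive density in $\fa$ for some $m$.
\end{lemma}

\begin{proof}
By Wiener's ergodic theorem, $\{f\le m\}$ has a density $\delta_m$ along the balls centered at $0$. It equals the conditional probability of $\{f(0)\le m\}$ given the invariant $\sigma$-algebra, so $\delta_m\to1$ almost surely. Suppose that $f(v_n)\ge2L\epsilon|v_n|$ with $\epsilon>0$ and $|v_n|\to\infty$. Then $f>m$ on $B(v_n,\epsilon|v_n|)$ for large $n$, so $1-\delta_m\ge(\epsilon/(1+\epsilon))^r$ for every $m$. Hence $f(v)=o(|v|)$ almost surely.

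Choose $1\le t_1<t_2<\cdots$ tending to infinity such that, with probability at least $1-2^{-j}$, we have $f(v)\le|v|/j$ for all $|v|\ge t_j$. The function $\theta(t)=\inf_j(t_j+t/j)$ is a gauge, and $\theta(t)\ge t/i$ for $t\le t_{i+1}$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\section{Flats to flats}\label{s:flats}

Fix a $G$-invariant probability measure $\mu$ on $\cS$. In this section we show that, for almost every $D$, every quasi-isometric embedding of $D$ carries almost every flat near a flat.

For $D\in\cS$ put $h(x)=h_D(x)=d(x,D)$. This is jointly continuous in $(D,x)$. Choose a maximal $1$-separated subset of $D$, and let $\pi$ be a Borel nearest-point map from $X$ onto it. For a $\kappa$-embedding $\phi\colon D\to X$, put $\bphi=\phi\circ\pi$. This map is Borel, it is within $2\kappa$ of $\phi$ on $D$, and
\begin{equation}\label{e:ext}
\kappa^{-1}d(x,y)-\kappa(3+h(x)+h(y))\le d(\bphi(x),\bphi(y))\le\kappa d(x,y)+\kappa(3+h(x)+h(y)).
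\end{equation}

\begin{definition}\label{d:good}
Let $\theta$ be a gauge. An element $g\in G$ is \emph{$\theta$-good} for $D$ if for every $v\in\fa$ there is $v'\in\fa$ with $|v-v'|\le\theta(|v|)$ and
\[
h_D\bigl(g\exp(v')k_\beta[u]\bigr)\le\theta(|v|)+\theta(|u|)\quad\text{for all }\beta\in\Sigma,\ u\in\fa.
\]
\end{definition}

This is a closed $G$-invariant condition on $(D,g)$. Taking $u=0$, we see that it implies
\begin{equation}\label{e:good}
h_D(g[v])\le3\theta(|v|).
\end{equation}

\begin{prop}\label{p:good}
There are a gauge $\theta_\mu$ and an invariant conull Borel set $\Omega_0\subseteq\cS$ such that for every $D\in\Omega_0$, almost every $g\in G$ is $(\theta_\mu+m)$-good for some integer $m\ge0$.
\end{prop}

\begin{prop}[Flats to flats]\label{p:flat}
Given $\theta$ and $\kappa$, there is $T=T(\theta,\kappa)$ with the following property. If $\phi\colon D\to X$ is a $\kappa$-embedding and $g$ is $\theta$-good for $D$, then there are $g'\in G$ and a symmetry $\sigma$ such that
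\begin{enumerate}
\item $d(\bphi(go),g'o)\le T$;
\item $\bphi(g[tv])\to g'[\sigma v]_\infty$ as $t\to+\infty$, for every $v\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}[\bf Proof of Proposition~\ref{p:good}]
Lemma~\ref{l:sub}, applied to $u\mapsto h_D(e[u])$, gives a gauge $\theta_1$ for which
\[
m_0(D)=\sup_u\bigl(h_D(e[u])-\theta_1(|u|)\bigr)^+
\]
is almost surely finite. The function $m_0$ is lower semicontinuous. Hence
\[
f(v)=\min_{v'\in\fa}\Bigl(|v-v'|+\max_{\beta\in\Sigma}m_0\bigl(k_\beta^{-1}\exp(-v')D\bigr)\Bigr)
\]
is measurable in $D$, and the minimum is attained. It is almost surely finite, $1$-Lipschitz in $v$, and stationary. Let $\theta_2$ be the gauge given by Lemma~\ref{l:sub} for $f$, and put $\theta_\mu=\theta_1+\theta_2$. Then $e$ is $(\theta_\mu+m)$-good as soon as $m\ge\sup_v(f(v)-\theta_2(|v|))^+$. The proposition follows from invariance and Fubini's theorem.
\end{proof}

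\subsection{Flats in the asymptotic cone}

The proof of the next lemma follows \cite[\S3]{FW} and \cite[\S3]{FN}.

\begin{lemma}\label{l:cone}
Fix $\theta$ and $\kappa$. Let $\phi_n\colon D_n\to X$ be $\kappa$-embeddings, let $g_n$ be $\theta$-good for $D_n$, and let $t_n\to\infty$. Form $X_\omega$ with base points $\bphi_n(g_no)$. Then $f(v)=(\bphi_n(g_n[t_nv]))_n$ is a similarity from $\fa$ onto an apartment. In a chart, its linear part is $\lambda w$ with $\lambda\in[\kappa^{-1},\kappa]$ and $w\in\hW$.
\end{lemma}

\begin{proof}
By \eqref{e:ext} and \eqref{e:good}, $f$ is a $\kappa$-bi-Lipschitz embedding. The same estimates show that $f(v)=(\bphi_n(g_n[t_nv_n]))_n$ whenever $v_n\to v$ along $\omega$.

\emph{Claim.} If $J$ is a wall of $\fa$ and $E$ is an apartment, then $f(J)\cap E$ lies in finitely many walls of $E$.

Write $J=v+\ker\beta$, and let $v_n'$ be given by Definition~\ref{d:good} for $t_nv$. The ultralimit of the flats $F_{g_n\exp(v_n')k_\beta}$ is a second copy $\fa'$ of $\fa$, which meets $\fa$ exactly along $J$. The functions $h_{D_n}/t_n$ tend to $0$ on bounded parts of $\fa'$. So $f$ extends to a bi-Lipschitz embedding of $\fa\cup\fa'$.

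By Fact~\ref{f:cone}(iv), the image of this extension lies in finitely many apartments $E_i$. By Fact~\ref{f:cone}(ii), the frontiers in $E$ of the sets $E\cap E_i$ lie in finitely many walls. Suppose that $x\in J$ and that $f(x)\in E$ lies on none of these frontiers. Each $E_i$ then misses $f(x)$ or coincides with $E$ near $f(x)$. So a neighborhood of $x$ in $\fa\cup\fa'$ embeds in $E\cong\R^r$. This contradicts invariance of domain, and the claim follows.

Let $U\subseteq\fa$ be the open set of points near which $f$ takes values in a single apartment. By the claim, at each point of $U$ where $f$ is differentiable, its derivative permutes the hyperplanes $\ker\beta$. By Lemma~\ref{l:linear}, the derivative lies in $\R_{>0}\hW$. So $f$ is locally $1$-quasiconformal on $U$, and hence smooth; see \cite[Chapter~5]{IM} for $r\ge3$, and use Weyl's lemma for $r=2$.

Locally, then, the derivative is $\lambda(x)w$ with $w\in\hW$ constant. Let $f_j$ be the orthonormal coordinates of $w^{-1}f$. For $j\ne i$ we have $\partial_i\lambda=\partial_i\partial_jf_j=\partial_j\partial_if_j=0$. Thus $f$ is locally a similarity on $U$.

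Fix $x\in U$. By Fact~\ref{f:cone}(v), the segment $[x,y]$ lies in $U$ for almost every $y$. Its image is a local geodesic of speed $\lambda(x)$ in a CAT(0) space, so it is a geodesic. By continuity, $d(f(x),f(y))=\lambda(x)|x-y|$ for all $y$. Hence $\lambda$ is constant and $f$ is a similarity. Its image is an apartment by Fact~\ref{f:cone}(i).
\end{proof}

\subsection{Passing to smaller scales}

Given $\phi$, $g$ and a flat $F$, put
\[
\err_F(t)=\sup_{|v|\le t}d\bigl(\bphi(g[v]),F\bigr).
\]
We argue by downward induction on the scale, in the spirit of \cite[\S7.1]{KL}.

\begin{lemma}\label{l:step}
Given $\theta$, $\kappa$ and $\epsilon>0$, there is $T_\epsilon>0$ such that for every $\kappa$-embedding $\phi\colon D\to X$, every $\theta$-good $g$, every flat $F$ and every $t\ge T_\epsilon$,
\[
\err_F(2t)\le t/\kappa\quad\Longrightarrow\quad\err_F(t)\le\epsilon t.
\]
\end{lemma}

\begin{proof}
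Otherwise, take counterexamples with $t_n\to\infty$ and apply Lemma~\ref{l:cone}. We obtain a similarity $f$ of ratio $\lambda\ge1/\kappa$ onto an apartment $E$, and an apartment $E'$, with $d(f(v),E')\le1/\kappa$ for all $|v|\le2$. We also obtain $v_1$ with $|v_1|\le1$ and $s=d(f(v_1),E')>0$.

By Fact~\ref{f:cone}(iii), the shortest segment from $E'$ to $f(v_1)$ can be prolonged by a ray in $E$. Along the resulting geodesic, $d(\cdot,E')$ is convex and $1$-Lipschitz, and initially equals arc length. So it always equals arc length. Moving a distance $\lambda$ beyond $f(v_1)$, we reach a point $f(v_2)$ with $|v_2|\le2$ and $d(f(v_2),E')=s+\lambda>1/\kappa$. This is a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{p:flat}]
Let $T=T_{1/(2\kappa)}$ and $t_n=2^nT$. Let $f$ be the map of Lemma~\ref{l:cone} for the constant sequences $\phi$ and $g$. Choose $s$ with $s|\beta(v_0)|\ge\|\beta\|$ for all $\beta\in\Sigma$, and let $F_n$ be a flat through the two points $\bphi(g[\pm st_nv_0])$. The ultralimit of the $F_n$ is an apartment containing $f(\pm sv_0)$.

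Every half-space bounded by a wall and containing $\pm sv_0$ contains the unit ball of $\fa$. So by Fact~\ref{f:cone}(ii), this apartment contains the image of the unit ball. Hence $\err_{F_n}(t_n)\le t_n/(2\kappa)$ for infinitely many $n$. For these $n$, Lemma~\ref{l:step} gives $\err_{F_n}(t_j)\le t_j/(2\kappa)$ for all $0\le j\le n$.

In particular, these flats pass within $T$ of $\bphi(go)$. A subsequence converges to a flat $F$ with $\err_F(t_j)\le t_j/(2\kappa)$ for all $j$. Applying Lemma~\ref{l:step} with arbitrary $\epsilon$, we get $\err_F(t)=o(t)$. Write $F=F_{g'}$ with $g'$ satisfying (i).

Let $g'[b(v)]$ be the projection of $\bphi(g[v])$ to $F$, and put $b_t(v)=b(tv)/t$. Since Lemma~\ref{l:cone} holds for every sequence of scales, there are $\lambda_t\in[\kappa^{-1},\kappa]$ and $w_t\in\hW$ such that
\[
\sup_{|v|\le1}|b_t(v)-\lambda_tw_tv|\longrightarrow0\quad\text{as }t\to\infty.
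\]
For $t'\in[t/2,t]$ we have $b_{t'}(v)=(t/t')b_t(t'v/t)$, so $\|\lambda_{t'}w_{t'}-\lambda_tw_t\|\to0$ uniformly in $t'$. As $\hW$ is finite, $w_t$ is eventually constant. After multiplying $g'$ on the right by an element of $K$ that normalizes $\fa$, this constant is a symmetry $\sigma$. Now (ii) follows.
\end{proof}

\section{The boundary map}\label{s:bdry}

The purpose of this section is to show that all the flats $F_{g'}$ come from a single isometry. We call $g$ \emph{good} if it is $(\theta_\mu+m)$-good for some $m$. Note that $F_{g'}$ and $\sigma=\sigma(g)$ are determined by Proposition~\ref{p:flat}(ii).

\begin{prop}\label{p:bdry}
Let $D\in\Omega_0$ and let $\phi\colon D\to X$ be a quasi-isometric embedding. There is $\gamma\in\Isom(X)$ such that $F_{g'}=\gamma F_g$ for almost every $g\in G$.
\end{prop}

Tits' theorem says that an automorphism of the spherical building of $G$, not necessarily type-preserving, that is a homeomorphism of $\cB$ is induced by an isometry of $X$; see \cite{Tit} and \cite[\S16]{Mos}. We need the following measurable version. It assumes neither continuity nor injectivity.

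\begin{theorem}\label{t:tits}
Let $\psi\colon\cB\to\cB$ be a Borel map and $\sigma$ a symmetry. Suppose that for almost every $g\in G$ there is $g'\in G$ with
\begin{equation}\label{e:apt}
\psi(gwP)=g'w^\sigma P\quad\text{for all }w\in W.
\end{equation}
Then $\psi$ agrees almost everywhere with the boundary map of an isometry of $X$.
\end{theorem}

\subsection{The map on an open cell}

Let $G_1$ be the conull Borel set of $g$ for which \eqref{e:apt} has a solution. The coset $g'Z$ is determined by $g$, and we choose $g\mapsto g'$ to be Borel. Let $\beta\in\Sigma$ and $u\in N_\beta$, and suppose that $g,gu\in G_1$. If $\beta>0$ on $w\fa^+$, then $u$ fixes $wP$, so $g'^{-1}(gu)'$ fixes $w^\sigma P$. Hence there is a unique $c(g,u)\in N_{\beta^\sigma}$ with
\[
(gu)'\in g'\,c(g,u)\,Z.
\]

Let $G_2$ be the conull set of $g\in G_1$ such that $gn\in G_1$ for almost every $n\in N$. Fix $g\in G_2$. Since $gnP=gP$, for almost every $n$ we can write $(gn)'=g'f(n)z(n)$ with $f(n)\in N$ and $z(n)\in Z$. Then
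\begin{equation}\label{e:cell}
\psi(gnw_0P)=g'f(n)w_0P.
\end{equation}
For $u\in N$ put $\partial_uf(n)=f(n)^{-1}f(nu)$, so that
\begin{equation}\label{e:cocycle}
\partial_{u_1u_2}f(n)=\partial_{u_1}f(n)\,\partial_{u_2}f(nu_1).
\end{equation}
For every $\beta\in\Sigma^+$ and every $u\in N_\beta$, we have for almost every $n$
\begin{equation}\label{e:root}
\partial_uf(n)=z(n)\,c(gn,u)\,z(n)^{-1}\in N_{\beta^\sigma}.
\end{equation}
We will show that $\partial_uf$ is constant.

\begin{lemma}\label{l:other}
Let $g\in G_2$ and let $\alpha,\beta\in\Sigma^+$ be distinct. If $u\in N_\beta$ and $x\in N_\alpha$, then $\partial_uf(nx)=\partial_uf(n)$ for almost every $n$.
\end{lemma}

\begin{proof}
Let $U<N$ be generated by the groups $N_\chi$ with $\chi\in\Sigma$ in the cone $\R_{>0}\alpha+\R_{\ge0}\beta$. Its Lie algebra is the sum of the root spaces in this cone. So $U$ contains $N_\alpha$, is normalized by $N_\beta$, and meets $N_\beta$ trivially. The group $U^\sigma$ generated by the corresponding $N_{\chi^\sigma}$ has the same properties with respect to $\alpha^\sigma$ and $\beta^\sigma$.

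By \eqref{e:cocycle} and \eqref{e:root}, for each $y\in U$ we have $f(ny)\in f(n)U^\sigma$ almost everywhere. Since $nxu=nu\cdot u^{-1}xu$, we get $f(nxu)\in f(nu)U^\sigma$ and $f(nx)\in f(n)U^\sigma$. Therefore
\[
\partial_uf(nx)\in U^\sigma\,\partial_uf(n)\,U^\sigma=\partial_uf(n)\,U^\sigma.
\]
Both $\partial_uf(nx)$ and $\partial_uf(n)$ lie in $N_{\beta^\sigma}$, so they are equal.
\end{proof}

The next lemma uses that $X$ is irreducible and of higher rank.

\begin{lemma}\label{l:same}
For every $\beta\in\Sigma$ and almost every $(g,u_1,u_2)\in G\times N_\beta\times N_\beta$,
\begin{equation}\label{e:hom}
c(g,u_1u_2)=c(g,u_1)\,c(g,u_2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta\in\Sigma^+$ and $g\in G_2$. By \eqref{e:cocycle} and \eqref{e:root}, the identity \eqref{e:hom} at $(gn,u_1,u_2)$ is equivalent, for almost every $n$, to
\begin{equation}\label{e:inv}
\partial_{u_2}f(nu_1)=\partial_{u_2}f(n).
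\end{equation}
Suppose first that $\beta$ is not simple. By Lemma~\ref{l:other}, $\partial_{u_2}f$ is essentially invariant under right translation by every simple root group. These groups generate $N$, so \eqref{e:inv} holds almost everywhere. By Fubini's theorem the lemma holds for $\beta$.

Next let $k\in K$ represent $w\in W$. If $g\in G_1$, then $gk\in G_1$, and $y=g'^{-1}(gk)'$ normalizes $\fa$ and represents $w^\sigma$. Applying this to $g$ and to $gkuk^{-1}$ gives
\[
c(gk,u)=y^{-1}c(g,kuk^{-1})\,y\qquad(u\in N_\beta)
\]
whenever either side is defined. Here $y$ does not depend on $u$. So the set of roots for which the lemma holds is $W$-invariant.

Every $\beta\in\Sigma$ lies in the $W$-orbit of a simple root $\alpha$. Reflecting $\alpha$ in a neighboring simple root gives a positive root that is not simple. This proves the lemma.
\end{proof}

\begin{lemma}\label{l:affine}
For almost every $g$ there are $n_0\in N$ and a continuous homomorphism $\tau\colon N\to N$ such that $f(n)=n_0\tau(n)$ for almost every $n$.
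\end{lemma}

\begin{proof}
By Lemma~\ref{l:same}, for almost every $g$ and every $\beta\in\Sigma^+$, the identity \eqref{e:inv} holds for almost every $(n,u_1,u_2)\in N\times N_\beta\times N_\beta$. Fix such $g$. A conull subgroup of a Lie group is the whole group. So for almost every $u\in N_\beta$, the function $\partial_uf$ is essentially invariant under $N_\beta$. By Lemma~\ref{l:other} it is essentially invariant under all of $N$, and so it is essentially constant.

By \eqref{e:cocycle}, the elements $u\in N$ for which $\partial_uf$ is essentially a constant $\tau(u)$ form a subgroup, and $\tau$ is a homomorphism on it. This subgroup contains every $N_\beta$ with $\beta\in\Sigma^+$, so it is $N$. The homomorphism $\tau$ is measurable, hence continuous. Finally, choose $n_1$ such that $f(n_1u)=f(n_1)\tau(u)$ for almost every $u$, and put $n_0=f(n_1)\tau(n_1)^{-1}$.
\end{proof}

\subsection{Continuity and injectivity}

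\begin{proof}[\bf Proof of Theorem~\ref{t:tits}]
By \eqref{e:cell} and Lemma~\ref{l:affine}, there is a conull set $\cB_1\subseteq\cB$ such that for $\xi\in\cB_1$, the map $\psi$ agrees almost everywhere on $O(\xi)$ with a continuous map
\begin{equation}\label{e:affine}
O(\xi)\longrightarrow O(\psi(\xi)),\qquad gnw_0P\longmapsto g'n_0\tau(n)w_0P.
\end{equation}
Any two chambers lie in a common $O(\xi)$ with $\xi\in\cB_1$. The maps \eqref{e:affine} agree on overlaps by continuity, so they define a continuous map of $\cB$ equal to $\psi$ almost everywhere. Replace $\psi$ by this map, and remove from $\cB_1$ the null set where $\psi$ was changed.

Let $s$ be a simple reflection. By \eqref{e:apt}, the chambers $\psi(gP)$ and $\psi(gsP)$ share a panel of type $s^\sigma$ for almost every $g$, and hence for every $g$. In particular, $\psi$ does not increase gallery distance.

Suppose that $\psi$ is not injective. Then for some $\xi\in\cB_1$ the homomorphism $\tau$ in \eqref{e:affine} has a nontrivial kernel. So for \emph{every} $\eta\in O(\xi)$ there is $\eta'\ne\eta$ with $\psi(\eta')=\psi(\eta)$, and we may take $\eta\in\cB_1$. In an apartment containing $\eta$ and $\eta'$, let $\zeta$ be the chamber opposite to $\eta$. By \eqref{e:affine} for $\eta$, the chambers $\psi(\zeta)$ and $\psi(\eta)$ are opposite. But $\zeta$ is not opposite to $\eta'$, so $\psi(\zeta)$ is not opposite to $\psi(\eta')$. This is a contradiction.

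By invariance of domain, $\psi$ is a homeomorphism of the closed connected manifold $\cB$. The chambers containing a panel of type $s$ form a sphere of some dimension $m_s\ge1$, and $\psi$ embeds it in the corresponding sphere for a panel of type $s^\sigma$. So $m_s\le m_{s^\sigma}$. Since $\sigma$ permutes the simple reflections, equality holds, and these embeddings are onto. Thus $\psi$ is an automorphism of the building, and Tits' theorem applies.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{p:bdry}]
Let $g$ and $g_1$ be good, and take two rays in $F_g$ and $F_{g_1}$ with the same endpoint. By \eqref{e:ext} and \eqref{e:good}, their images under $\bphi$ at time $t$ are $o(t)$ apart, and they move away from $o$ linearly. So the limit in Proposition~\ref{p:flat}(ii) depends only on $g[v]_\infty$.

On each chamber of $\partial F_g$, this limit map changes types by $\sigma(g)$. Hence $\sigma(g)=\sigma(g_1)$ whenever $\partial F_g$ and $\partial F_{g_1}$ share a chamber. The map $g\mapsto(gP,gw_0P)$ sends the Haar measure class to the product class. By Fubini's theorem, some chamber is therefore joined to almost every other chamber by a flat $F_g$ with $g$ good. So $\sigma(g)$ is almost everywhere equal to a constant $\sigma$.

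For $\xi\in\cB$, let $\ell_\xi$ be the unit speed ray from $o$ to $\xi$. Put $\psi(\xi)=\lim_n\bphi(\ell_\xi(n))$ when this limit exists and lies in $\cB$, and $\psi(\xi)=\xi$ otherwise. Then $\psi$ is Borel. For good $g$, the comparison of asymptotic rays above gives $\psi(g[wv_0]_\infty)=g'[\sigma(g)wv_0]_\infty$. So \eqref{e:apt} holds almost everywhere.

Let $\gamma$ be the isometry given by Theorem~\ref{t:tits}. For almost every $g$, the flats $F_{g'}$ and $\gamma F_g$ have the same chambers at infinity, so they coincide.
\end{proof}

\section{The error field}\label{s:error}

We now prove Theorem~\ref{tA}, by locating a point through the good flats that pass near it. Let $\vol$ be a Haar measure on $G$, and put $U_x=\{g\in G:d(go,x)\le1\}$.

\begin{proof}[\bf Proof of Theorem~\ref{tA}]
For $D\in\Omega_0$, let $\cG_m(D)$ be the set of $(\theta_\mu+m)$-good elements. Let $m(D,x)$ be the least $m$ with
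\[
\vol(\cG_m(D)\cap U_x)>\tfrac12\vol(U_x).
\]
This function is finite, Borel and $G$-invariant, and it is upper semicontinuous in $x$.

Let $\phi\colon D\to X$ be a $\kappa$-embedding, and let $\gamma$ be given by Proposition~\ref{p:bdry}. Fix $z\in X$ and put $m=m(D,z)$. By \eqref{e:good}, $h(z)\le3(\theta_\mu(0)+m)+1$. For almost every $g\in\cG_m(D)\cap U_z$, Proposition~\ref{p:flat}(i) and \eqref{e:ext} give
\[
d(\gamma^{-1}\bphi(z),F_g)\le T(\theta_\mu+m,\kappa)+\kappa(5+2h(z)).
\]
By Lemma~\ref{l:many}, $d(\bphi(z),\gamma z)\le\rho_m$, where $\rho_m$ depends only on $m$, $\kappa$ and $\theta_\mu$. We may take $\rho_m$ nondecreasing in $m$. Define
\[
\cR_\kappa(D,x)=\inf_{z\in X}\bigl(\rho_{m(D,z)}+\kappa(5+2h(z))+(2\kappa+1)d(x,z)\bigr).
\]
By upper semicontinuity, the infimum may be taken over a countable dense set, so $\cR_\kappa$ is Borel. It satisfies (i). From \eqref{e:ext} and $h(x)\le h(z)+d(x,z)$ we get, for all $x\in X$,
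\begin{equation}\label{e:all}
h(x)\le\cR_\kappa(D,x)\qquad\text{and}\qquad d(\bphi(x),\gamma x)\le\cR_\kappa(D,x)-2\kappa.
\end{equation}
This implies \eqref{e:A}.

It remains to prove uniqueness. Let $\Omega$ be the set of $D\in\Omega_0$ such that $\cR_\kappa(D,\ell_\xi(t))=o(t)$ for every $\kappa$ and almost every $\xi\in\cB$. It is invariant and Borel. It is conull by Lemma~\ref{l:sub}, applied to $v\mapsto\cR_\kappa(D,e[v])$, and Fubini's theorem.

Say that a sequence $(x_n)$ \emph{tracks} $\xi\in\cB$ if $d(x_n,\ell_\xi(n))=o(n)$. For $D\in\Omega$, almost every $\xi$ is tracked by a sequence in $D$, by \eqref{e:all}. Any isometry $\gamma$ satisfying \eqref{e:A} has the following property:
\begin{equation}\label{e:track}
\text{for a.e.\ $\xi$, if $(x_n)\subseteq D$ tracks $\xi$, then $(\phi(x_n))$ tracks $\gamma\xi$.}
\end{equation}
Since $\Isom(X)$ acts faithfully and continuously on $\cB$, this property determines $\gamma$.
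\end{proof}

The characterization \eqref{e:track} shows that the shadow does not depend on $\kappa$, and that maps at bounded distance have the same shadow. Isometries preserve the null sets of $\cB$. So it also shows that, for maps with domains in $\Omega$, the shadow of a composition is the composition of the shadows.

\section{Arithmeticity}\label{s:arith}

In this section $\mu$ is ergodic, and we prove Theorem~\ref{tB}. Fix one sample $D_0$. The shadows of the quasi-isometries from $D_0$ to a random $D$, with a fixed constant, form an invariant random subset of $G$. We show that either $D$ is a net, or this subset is discrete and gives rise to an approximate lattice. We then apply the following result.

\begin{theorem}[{Machado \cite[Theorem~2]{Mac}}]\label{t:mac}
Let $\Lambda=\Lambda^{-1}\subseteq G$ contain $e$. Suppose that $e$ is isolated in $\Lambda^2$, and that $\Lambda^2\subseteq\Lambda\Phi$ for a finite set $\Phi$. Suppose also that there is a random nonempty closed set $Q\subseteq G$ with left-invariant law such that $Q^{-1}Q\subseteq\Lambda^2$ almost surely. Then $\Lambda$ is arithmetic.
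\end{theorem}

The hypotheses say that $\Lambda$ is a $\star$-approximate lattice in the sense of \cite{Mac}. There the groups may have finitely many real components, and $H$ may have $p$-adic factors. One passes to identity components and to compact open subgroups, and then divides by the latter. This does not change the commensurability class of the model set, by the following observation. If $V'\subseteq H$ is compact, then
\begin{equation}\label{e:window}
\pr_G(\Delta\cap(G\times V'))\subseteq M\Phi\quad\text{for some finite }\Phi.
\end{equation}
Indeed, cover $V'$ by finitely many right translates of a neighborhood $V_0$ of $e$ with $V_0V_0^{-1}\subseteq V$. If the $H$-coordinates of $\delta,\delta'\in\Delta$ lie in the same translate, then $\delta\delta'^{-1}\in G\times V$.

\subsection{Sets of shadows}

It is convenient to use a symmetric form of quasi-isometry. A \emph{$\kappa$-correspondence} between $D$ and $D'$ is a set $\cC\subseteq D\times D'$ that projects onto both factors and satisfies
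\[
\kappa^{-1}(1+d(x,y))\le1+d(x',y')\le\kappa(1+d(x,y))\quad\text{for all }(x,x'),(y,y')\in\cC.
\]
Every map $D\to D'$ with graph in $\cC$ is a $\kappa$-quasi-isometry, and any two such maps are at bounded distance. If $D\in\Omega$, we call their common shadow the shadow of $\cC$. Conversely, a $\kappa$-quasi-isometry $\phi$ gives the $\kappa(1+2\kappa)$-correspondence $\{(x,x'):d(\phi(x),x')\le\kappa\}$, with the same shadow.

For $D\in\Omega$ and $D'\in\cS$, let $Q_\kappa(D,D')\subseteq\Isom(X)$ be the set of shadows of $\kappa$-correspondences between $D$ and $D'$. Put $\Lambda_\kappa(D)=Q_\kappa(D,D)\cap G$.

\begin{lemma}\label{l:Q}
Let $D\in\Omega$ and $D',D''\in\cS$.
\begin{enumerate}
\item $Q_\kappa(g_1D,g_2D')=g_2Q_\kappa(D,D')g_1^{-1}$ for $g_1,g_2\in G$.
\item If $D'\in\Omega$, then $Q_\kappa(D,D')^{-1}=Q_\kappa(D',D)$ and $Q_l(D',D'')Q_\kappa(D,D')\subseteq Q_{l\kappa}(D,D'')$.
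\item $d(\gamma o,D')\le\cR_\kappa(D,o)$ for every $\gamma\in Q_\kappa(D,D')$.
\item The set $\{(\gamma,D'):\gamma\in Q_\kappa(D,D')\}$ is closed in $\Isom(X)\times\cS$.
\end{enumerate}
Moreover, quasi-isometry is a Borel relation on $\cS$.
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from \eqref{e:track}, and (iii) follows from \eqref{e:all}.

Suppose that $D_n\to D_\infty$ and $D_n'\to D_\infty'$ in $\cS$. Let $\cC_n$ be $\kappa$-correspondences between $D_n$ and $D'_n$ that all meet a fixed compact subset of $X\times X$. Then a sequence of pairs in $\cC_n$ is bounded as soon as one coordinate is bounded. So every subsequential Chabauty limit of the closures of the $\cC_n$ is a $\kappa$-correspondence between $D_\infty$ and $D_\infty'$. This shows that quasi-isometry is an $F_\sigma$ relation.

For (iv), take $D_n=D$, and suppose that the shadows $\gamma_n$ of $\cC_n$ converge to $\gamma$. We have $d(x',\gamma_nx)\le\cR_\kappa(D,x)$ on $\cC_n$. This bound provides the compact set needed above. It also passes to the limit, so the limiting correspondence has shadow $\gamma$.
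\end{proof}

\subsection{The approximate lattice}

Assume that Theorem~\ref{tB}(i) holds. By Fubini's theorem, the quasi-isometry class of some $D_1\in\Omega$ has positive measure. This class is invariant, so it is conull. This already proves (ii).

By Lemma~\ref{l:Q} and ergodicity, there are $l$ and a component of $\Isom(X)$ that $Q_l(D_1,D)$ meets for almost every $D$. Choose such a set $D_0\in\Omega$, and put $\kappa=l^2$. By Lemma~\ref{l:Q}(ii),
\[
Q(D)=Q_\kappa(D_0,D)\cap G
\]
is almost surely nonempty. It is closed and depends measurably on $D$ by Lemma~\ref{l:Q}(iv), and $Q(gD)=gQ(D)$.

Put $a_t=\exp(tv_0)$. By the Howe--Moore theorem \cite[Chapter~2]{Zim}, the flow $a_t$ is mixing on $(\cS,\mu)$.

\begin{prop}\label{p:disc}
If $e$ is not isolated in $\Lambda_k(D_0)$ for some $k$, then almost every $D$ is a net in $X$.
\end{prop}

\begin{proof}
Let $L$ be the set of $g\in G$ that belong to $\Lambda_{k\kappa^2}(D)$ for almost every $D$. It is symmetric and contains $e$. It is invariant under conjugation because $\mu$ is invariant. Since $L$ is separable and $\Lambda_{k\kappa^2}(D)$ is closed, $L\subseteq\Lambda_{k\kappa^2}(D)$ almost surely.

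\emph{Step 1: $L$ contains a unipotent one-parameter subgroup.} Choose $g_n=\exp(\epsilon_nY_n)\in\Lambda_k(D_0)$ with $\epsilon_n>0$, $\epsilon_n\to0$ and $Y_n\to Y\ne0$. Let $\chi$ be the highest restricted root. As $t\to+\infty$, the operators $e^{-t\chi(v_0)}\Ad(a_t)$ converge to the projection $\pr_\chi$ onto $\fg_\chi$. Since $\fg$ is simple, there is $b\in G$ with $Y'=\pr_\chi(\Ad(b)Y)\ne0$. Fix $s>0$, and define $t_n\to+\infty$ by $\epsilon_ne^{t_n\chi(v_0)}=s$.

Let $U$ be a compact neighborhood of $b$, and put $\cE=\{D:Q(D)\cap U\ne\emptyset\}$. Countably many left translates of $U$ cover $G$, so $\mu(\cE)>0$. For each $n_0$, the set $\cE'=\cS\smallsetminus\bigcup_{n\ge n_0}a_{t_n}\cE$ satisfies
\[
0=\lim_n\mu(\cE'\cap a_{t_n}\cE)=\mu(\cE')\mu(\cE).
\]
So almost surely $Q(D)$ meets $a_{t_n}U$ for infinitely many $n$.

Let $U$ run through a countable neighborhood basis of $b$. For almost every $D$ we find, along a subsequence, elements $q_n=a_{t_n}b_n\in Q(D)$ with $b_n\to b$. Then
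\[
q_ng_nq_n^{-1}=\exp\bigl(\epsilon_n\Ad(a_{t_n})\Ad(b_n)Y_n\bigr)\longrightarrow\exp(sY').
\]
By Lemma~\ref{l:Q}(ii), the left side lies in the closed set $\Lambda_{k\kappa^2}(D)$. Hence $\exp(\R Y')\subseteq L$.

\emph{Step 2: $L^{4r}o=X$.} The vector $Y'$ defines a homomorphism $\SL_2(\R)\to G$. It sends the upper unipotent group onto $\exp(\R Y')$, and the positive diagonal group onto $\exp(\R\chi^\vee)$, where $\chi^\vee\in\fa$ is the coroot. Every diagonal matrix in $\SL_2(\R)$ is a product of four elementary matrices. So $\exp(\R\chi^\vee)\subseteq L^4$. The $W$-orbit of $\chi^\vee$ spans $\fa$, so $\exp(\fa)\subseteq L^{4r}$. Conjugating by $K$ gives $L^{4r}o=X$.

Almost surely $L^{4r}\subseteq\Lambda_j(D)$ with $j=(k\kappa^2)^{4r}$. By Lemma~\ref{l:Q}(iii), every point of $X$ is then within $\cR_j(D,o)$ of $D$.
\end{proof}

\begin{prop}\label{p:approx}
If $e$ is isolated in $\Lambda_k(D_0)$ for every $k$, then $\Lambda=\Lambda_{\kappa^2}(D_0)$ is arithmetic.
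\end{prop}

\begin{proof}
Write $Q=Q(D)$. By Lemma~\ref{l:Q}(ii), $\Lambda$ is symmetric, $Q^{-1}Q\subseteq\Lambda$ almost surely, and $e$ is isolated in every power of $\Lambda$. In view of Theorem~\ref{t:mac}, it remains to cover $\Lambda^2$ by finitely many translates of $\Lambda$. We use Ruzsa's covering argument; compare \cite{Mac}.

The random set $Q$ is nonempty and uniformly discrete, with a deterministic bound. Its intensity measure is left-invariant, so it equals $\iota\vol$ with $0<\iota<\infty$. Choose an open neighborhood $U$ of $e$ with $UU^{-1}\cap\Lambda^5=\{e\}$. Let $\Phi\subseteq\Lambda^2$ be maximal subject to $xy^{-1}\notin\Lambda$ for all distinct $x,y\in\Phi$. By maximality, $\Lambda^2\subseteq\Lambda\Phi$.

The product map $Q\times\Phi\times U\to G$ is injective. Indeed, if $qxu=q'yu'$, then $u'u^{-1}=y^{-1}q'^{-1}qx\in\Lambda^5$, so $u=u'$. Then $xy^{-1}=q^{-1}q'\in\Lambda$, so $x=y$. Counting the preimages of $e$ and using that $G$ is unimodular, we obtain
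\[
1\ge\sum_{x\in\Phi}\mathbb E\,\bigl|Q\cap U^{-1}x^{-1}\bigr|=|\Phi|\,\iota\vol(U).
\]
So $\Phi$ is finite.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{tB}]
We have seen that (i) implies (ii), and the converse is trivial.

Assume (i). If $D\in\Omega$ is $s$-dense in $X$, then each $g\in G$ is the shadow of the $(1+2s)$-correspondence $\{(x,x'):d(gx,x')\le s\}$. So in the case of Proposition~\ref{p:disc}, (iii) holds with $\Lambda$ any lattice in $G$. Otherwise Proposition~\ref{p:approx} applies. For $D\in\Omega$ and $q\in Q(D)$, the arithmetic set $q\Lambda q^{-1}$ lies in $\Lambda_{\kappa^4}(D)$. So (iii) holds in both cases. The last assertion of the theorem follows from (iii) and Lemma~\ref{l:Q}(iii).

Now assume (iii). By the theorems of Birkhoff and Fubini, we can fix $D\in\Omega$ with two properties. First, for almost every $g$ the path $t\mapsto(ga_t)^{-1}D$ equidistributes with respect to $\mu$. Second, $M\subseteq\Lambda_k(D)\Phi$ for some $k$, some finite $\Phi$ and some model set $M$, with data $H,\Delta,V$.

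Choose compact neighborhoods $C_0\subseteq G$ and $V_0\subseteq H$ of the identities, with $V_0V_0^{-1}\subseteq V$. Apply Birkhoff's theorem to right translation by $(a_t,e)$ on $\Delta\backslash(G\times H)$. For almost every $(g,y)\in C_0\times V_0$, the set of $t>0$ with $(ga_t,y)\in\Delta(C_0\times V_0)$ has positive density. Fix such a pair for which $g$ also has the equidistribution property.

For these $t$, the relevant element of $\Delta$ has $H$-coordinate in $yV_0^{-1}\subseteq V$. So $ga_t\in MC_0$, and we can write $ga_t=\lambda b$ with $\lambda\in\Lambda_k(D)$ and $b$ in the compact set $C=\Phi C_0$. By Lemma~\ref{l:Q}(i), $b^{-1}\in Q_k(D,(ga_t)^{-1}D)$. Thus the path spends a positive proportion of its time in
\[
\{D'\in\cS:Q_k(D,D')\cap C^{-1}\ne\emptyset\}.
\]
This set is closed by Lemma~\ref{l:Q}(iv), so it has positive measure by the portmanteau theorem. All of its elements are quasi-isometric to $D$. This proves (i).
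\end{proof}

\section{Random subsets of lattices}\label{s:lattices}

We finally prove Theorems~\ref{tC} and~\ref{tD}. The first rests on the fact that a nonuniform lattice has no room for a smaller model set.

\begin{lemma}\label{l:ratner}
Let $\Gamma<G$ be a nonuniform lattice and $M$ a model set. If $M\subseteq\Gamma C$ for a compact set $C$, then $\Gamma\subseteq M\Phi$ for a finite set $\Phi$.
\end{lemma}

\begin{proof}
Let $M$ have data $H,\Delta,V$. Embed $G$ in $G\times H\times G$ by $g\mapsto(g,e,g)$, and let $x_0$ be the base point of $(\Delta\times\Gamma)\backslash(G\times H\times G)$. The group $G$ is generated by unipotent one-parameter subgroups. By Ratner's orbit closure theorem \cite{Rat}, the closure of $x_0G$ is $x_0L$ for a closed connected subgroup $L\supseteq G$ in which $L\cap(\Delta\times\Gamma)$ is a lattice.

The Lie algebra of $L$ is a $\fg$-submodule of $\fg\oplus\fh\oplus\fg$, and $\fg$ acts trivially on $\fh$. So it is the sum of a subalgebra of $\fh$ and a submodule of $\fg\oplus\fg$ containing the diagonal. As $\fg$ is simple, this submodule is either $\fg\oplus\fg$ or the diagonal.

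In the first case, for every $g\in G$ there are $g_n\in G$ with $\Delta(g_n,e)\to\Delta(e,e)$ and $\Gamma g_n\to\Gamma g$. Fix a compact neighborhood $C_0$ of $e$ in $G$. The first convergence gives $g_n\in MC_0\subseteq\Gamma CC_0$ for large $n$. So $G=\Gamma CC_0$, which contradicts nonuniformity.

Hence $L=\{(g,y,g):g\in G,\ y\in H'\}$ for a closed subgroup $H'<H$. This means that
\[
\Delta_1=\{\delta\in\Delta\cap(G\times H'):\pr_G(\delta)\in\Gamma\}
\]
is a lattice in $G\times H'$. Its projection $\Gamma_1\subseteq\Gamma$ is discrete. So $\Gamma_1$ is a lattice in $G$, and $\Delta_1\cap H'$ is a lattice in $H'$ \cite[Chapter~I]{Rag}. Since $\Delta\cap H$ is trivial, $H'$ is compact. By \eqref{e:window}, finitely many right translates of $M$ cover $\Gamma_1$. As $\Gamma_1$ has finite index in $\Gamma$, the lemma follows.
\end{proof}

Let $\Gamma$ now be a lattice in a connected finite cover $\widetilde G$ of $G$. By Lubotzky--Mozes--Raghunathan \cite{LMR}, the orbit map $\Gamma\to X$ is a quasi-isometric embedding. Let $S$ be an invariant random nonempty subset of $\Gamma$. Choose $g$ independently of $S$ and uniformly in a fundamental domain for $\widetilde G/\Gamma$. Then
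\begin{equation}\label{e:induce}
D=gSo
\end{equation}
is an invariant random subset of $X$, and it is quasi-isometric to $S$. Its law is a factor of the induced action, so it is ergodic if the law of $S$ is.

\begin{proof}[\bf Proof of Theorem~\ref{tC}]
Any two nets in $\Gamma$ are quasi-isometric. For the converse, ergodic decomposition lets us assume that both laws are ergodic. Suppose that $S$ and $S'$ are quasi-isometric with positive probability. By Fubini's theorem, $S$ lies in some fixed quasi-isometry class with positive probability. So the random set \eqref{e:induce} satisfies Theorem~\ref{tB}(i).

Conjugates of model sets are model sets. Hence almost surely there is a model set $M$ such that $Mo$ lies in a bounded neighborhood of $So$, and in particular of $\Gamma o$. By Lemma~\ref{l:ratner}, applied to the image of $\Gamma$ in $G$, the orbit $\Gamma o$ lies in a bounded neighborhood of $Mo$. So it lies in a bounded neighborhood of $So$, and $S$ is a net in $\Gamma$. The same argument applies to $S'$.
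\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{tD}]
By \eqref{e:induce}, we may assume that $D$ is an invariant random subset of $X$. In the Bernoulli case we replace $D'$ by its image under the orbit map. In both cases, the events that $D'$ meets pairwise disjoint balls are independent. Moreover, for each radius there is $q<1$ such that $D'$ meets any ball of that radius with probability at most $q$.

Fix $\kappa$ and a compact set $C\subseteq\Isom(X)$, and condition on $D\in\Omega$. It suffices to show that almost surely no $\kappa$-embedding $D\to D'$ has its shadow in $C$. By Lemma~\ref{l:sub}, we may assume that $\{x\in F_e:\cR_\kappa(D,x)\le\rho\}$ has positive density in $F_e$ for some $\rho$. For large $t$, this set contains a $(2\rho+3)$-separated subset $I_t\subseteq B(o,t)$ with $|I_t|\ge c_1t^r$, where $c_1>0$. If $\gamma$ is the shadow of a $\kappa$-embedding $D\to D'$, then \eqref{e:all} gives $d(\gamma x,D')\le\rho$ for all $x\in I_t$.

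The norm of $\Ad(g)$ is at most exponential in $d(o,go)$. So there is a set $C_t$ of at most $e^{c_2t}$ isometries such that every $\gamma\in C$ is uniformly within distance $1$ on $B(o,t)$ of an element of $C_t$. For each $\gamma'\in C_t$, the closed balls of radius $\rho+1$ around the points of $\gamma'I_t$ are disjoint. The probability that $D'$ meets all of them for some $\gamma'\in C_t$ is therefore at most $e^{c_2t}q^{c_1t^r}$. Since $r\ge2$, this tends to $0$ as $t\to\infty$.
\end{proof}

\appendix
\section{Two geometric lemmas}

\begin{lemma}\label{l:linear}
A linear automorphism of $\fa$ that permutes the hyperplanes $\ker\beta$, $\beta\in\Sigma$, is a positive multiple of an orthogonal map.
\end{lemma}

\begin{proof}
Suppose that the map preserves each hyperplane. Then every root is an eigenvector of its transpose. The sum of two neighboring simple roots is a root, so their eigenvalues agree. The Dynkin diagram is connected, so the map is a scalar.

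It follows that the maps in the statement with determinant $\pm1$ form a finite group. This group contains $W$ and preserves some inner product. Since $W$ acts irreducibly, that inner product is a multiple of the given one.
\end{proof}

\begin{lemma}\label{l:many}
For every $T$ there is $\rho$ such that for all $x,y\in X$,
\[
\vol\{g\in U_x:d(y,F_g)\le T\}>\tfrac12\vol(U_x)\quad\Longrightarrow\quad d(x,y)\le\rho.
\]
\end{lemma}

\begin{proof}
We may take $x=o$. If the statement fails, there are points $y_n\to\xi\in\partial X$ satisfying the hypothesis. By Fatou's lemma, the set of $g\in U_o$ with $d(y_n,F_g)\le T$ for infinitely many $n$ has positive measure. For such $g$ we have $\xi\in\partial F_g$, so $g^{-1}\xi$ lies in the finite set $G\xi\cap\partial F_e$. These $g$ lie in finitely many cosets of the stabilizer of $\xi$. That stabilizer is a proper parabolic subgroup and has measure zero, a contradiction.
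\end{proof}

\end{document}
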